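\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{Mtheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\irr}{\mathrm{irr}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\GG}{{\mathbb G}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\oCM}{{\overline{\mathcal M}}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\lat}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{A note on curves of any genus on toric surfaces in any characteristic}
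\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the irreducible components of Severi varieties on polarized toric surfaces over an algebraically closed field of arbitrary characteristic. We do this in genus one for every polygon, and in all higher genera for every polygon with at least four boundary lattice points, apart from kites. The components correspond to the affine sublattices that contain the boundary points of the polygon and sufficiently many of its interior points.
\end{abstract}

\maketitle

\section{Introduction}

Fix a convex lattice polygon $\Delta\subset\RR^2$ with $l$ boundary lattice points, and let $(X_\Delta,\CO(\Delta))$ be its polarized toric surface over an algebraically closed field. The {\em Severi variety} $V_{g,\Delta}^\irr\subset|\CO(\Delta)|$ parametrizes the integral curves of geometric genus $g$ that avoid the singularities of $X_\Delta$. In every characteristic, each of its components has dimension $l+g-1$, and the general member is transverse to the toric boundary \cite[Proposition~2.7]{CHT23}.

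Barash and Tyomkin \cite{BT25} counted the components for $g=1$ in characteristic zero. We remove the assumption on the characteristic, and, for all polygons outside two families, the assumption on the genus. Following \cite{LT23}, we call $\Delta$ a {\em kite} with respect to an affine lattice $M$ if in suitable coordinates on $M$ it is the convex hull of $(0,\pm1)$, $(-a,0)$, and $(b,0)$, where $a,b\ge0$.

\begin{Mtheorem}
Let the ground field be algebraically closed of any characteristic, and let $g\ge1$. If $g\ge2$, assume that
\begin{itemize}
\item[$(*)$] $l\ge4$, and $\Delta$ is not a kite with respect to any affine sublattice of $\ZZ^2$ containing $\partial\Delta\cap\ZZ^2$.
\end{itemize}
Then the irreducible components of $V_{g,\Delta}^\irr$ are in natural bijection with the affine sublattices $M\subseteq\ZZ^2$ such that
\begin{enumerate}
\item $\partial\Delta\cap M=\partial\Delta\cap\ZZ^2$, and
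\item $|\Delta^\circ\cap M|\ge g$.
\end{enumerate}
\end{Mtheorem}

Kites have $l=4$, so $(*)$ holds whenever $l\ge5$, whatever the singularities of $X_\Delta$ and the lengths of the sides of $\Delta$.

The Severi varieties of the complex plane are irreducible by Harris \cite{Har86}, and those of Hirzebruch surfaces by \cite{Tyo07}. Christ, He, and Tyomkin proved irreducibility in every characteristic, first for the plane \cite{CHT23} and then for a large class of $h$-transverse polygons \cite{CHT25}; see \cite{Bou16,Lan20} for other approaches. Over $\mathbb C$, Lang and Tyomkin showed that the number of lattices in the Main Theorem bounds the number of components from below, and they expected equality for sufficiently ample polarizations \cite[Theorem~A]{LT23}. They also found kites with more components than this \cite[Theorem~B]{LT23}, so the exclusion of kites cannot be dropped. We do not count the components for kites when $g\ge2$. We expect the Main Theorem to hold for $l=3$ and $g\ge2$ as well, but our argument does not cover that case.

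As in \cite{Har86}, the proof is an induction on the genus. From \cite{CHT23,CHT25} we take the ideas of crossing walls in the tropicalization of a component, of lowering the genus along a contracted edge, and of recognizing a component by a tropical curve with a unique lift. Those papers rely on floor decompositions, which a general polygon does not admit. We show instead that every component has a tropicalization dual to a triangulation of $\Delta$ with $g$ interior vertices. The description of elliptic curves by torsion points in \cite{BT25}, applied to a single cell, then allows us to move these vertices one at a time. With these moves we degenerate each component to genus $g-1$, which was known for $h$-transverse polygons in characteristic zero or large characteristic \cite{CHT22}, and we show that a component is determined by its degeneration.

\section{Preliminaries}

\subsection*{Conventions and notation}
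The ground field $k$ has characteristic $p\ge0$; if $p=0$, every positive integer counts as prime to $p$. Set $B:=\partial\Delta\cap\ZZ^2$ and $d:=l+g-1$, and let $\TT$ be the torus. Lengths of segments and heights over lines are measured in the lattice. We write $\lat S$ for the affine lattice generated by $S\subset\ZZ^2$, and set $M_0:=\lat B$. The quotient $\ZZ^2/\lat S$ is a group with zero element $\lat S$, and it is cyclic if $S$ contains two consecutive points of $B$. We call $S$ {\em tame} if this group is finite of order prime to $p$. For $p>0$, this means that $S$ is not contained in a line modulo $p$.

\subsection{Lattice polygons}
A lattice triangle $\tau$ and its reflection form a fundamental domain for the lattice $\lat\tau$ generated by its vertices. Hence every non-zero element of $\ZZ^2/\lat\tau$ has, up to sign, a {\em representative} in $\tau$ that is not a vertex. Recall also that a polygon with no interior lattice points has width one or is twice a primitive triangle; see, e.g., \cite{BT25}.

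Let $l\ge4$. For $b\in B$, denote its neighbors in $B$ by $b^\pm$. The {\em corner} $T_b$ is the interior of $\conv(b^-,b,b^+)$. It meets $\overline T_{b'}$ only if $b'\in\{b,b^\pm\}$. If $m\in\Delta^\circ\setminus T_b$, then $m,b^-,b,b^+$ lie on the boundary of their convex hull, which we denote by $R_b(m)$. We say that $u\in\Delta^\circ\setminus\{m\}$ is {\em hidden} by $m$ if it lies in no $R_b(m)^\circ$.

\begin{lemma}\label{lem:hidden}
If $u$ is hidden by $m$, then either $u\in[m,b]$ with $m\in T_b$, or $u\in\conv(m,b,b^+)^\circ$ with $m\in T_b\cap T_{b^+}$. Consequently, $u$ and $m$ lie in the same non-empty set of corners, and $m$ is not hidden by $u$.
\end{lemma}
\begin{proof}
The triangles $\conv(m,b,b^+)$ cover $\Delta$, and $R_b(m)$ is the union of two of them. This gives the first assertion. The second follows by convexity, since $m$ lies in at most two corners, and these are adjacent.
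\end{proof}

\subsection{The lattice of a component}
Let $V$ be a component of $V_{g,\Delta}^\irr$ and $\KK$ an algebraic closure of $k(V)$. Let $f\colon C\to X_\Delta$ be the normalization of the generic curve over $\KK$, marked by the preimages $o_1,\dots,o_l$ of the boundary. Let $n_i$ be the primitive inner normal corresponding to $o_i$, and $N_0$ the lattice they generate. For $\chi\in N_0^\vee$, set $L_\chi:=\CO_C(\sum(\chi\cdot n_i)o_i)$. The $\chi$ with trivial $L_\chi$ form the dual of a lattice $N_0\subseteq N\subseteq\ZZ^2$. Rotation by $\pi/2$ turns $N$ into a lattice $M_0\subseteq M(V)\subseteq\ZZ^2$, the {\em lattice of $V$}; cf.\ \cite{LT23}. We call $V$ {\em primitive} if $M(V)=\ZZ^2$.

\begin{lemma}\label{lem:prim}
The components with lattice $M$ correspond bijectively to the primitive components for the pair $(\Delta,M)$.
\end{lemma}
\begin{proof}
The surface of $(\Delta,M)$ is given by the fan of $\Delta$ and the lattice $N$, so it has a finite map to $X_\Delta$. The map $f$ lifts to it if and only if $L_\chi$ is trivial for all $\chi\in N^\vee$. Two lifts differ by an element of the torus and hence belong to the same component. Conversely, the push-forward of curves has finite fibers. A general curve of a component maps birationally onto its image: otherwise the images would have fewer than $l$ boundary points and genus at most $g$, and would depend on fewer than $d$ parameters.
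\end{proof}

\subsection{Tropical curves}
Our valuations are trivial on $k$ and take values in lexicographically ordered groups $\RR^r$. A valuation of $\KK$ associates to $f$ a parametrized tropical curve; see \cite{CHT23}. Its graph is dual to the stable reduction of $(C;o_i)$. The length of an edge $e$ is the valuation of the smoothing parameter $q_e$. The slopes $u_e$ are the orders, at the special points, of the rescaled reductions of $f$ to the components.

A {\em type} $\Theta$ is a graph with slopes and with genera at the vertices. It is {\em weightless} if these genera vanish. We denote by $\sigma_\Theta$ the open cone of its edge lengths and vertex positions, and we say that $\Theta$ {\em occurs} if it arises from a valuation of $\KK$. Coarsening a valuation contracts the edges of infinitesimal length. Composing it with a valuation of the residue field replaces each vertex by the tropicalization of the corresponding component.

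A type is {\em non-degenerate} if the slopes at each vertex are non-zero and span $\RR^2$. We use the following two facts about curves with $l$ legs of slopes $n_i$.
\begin{itemize}
\item[(T1)] A curve of genus at most $g$ through $d$ general points is {\em simple}: it is trivalent, non-degenerate, of genus $g$, and dual to a subdivision of $\Delta$ into $l+2g-2$ triangles and some parallelograms \cite[Proposition~4.11]{Mik05}. Hence so is a general member of any family whose images depend on $d$ parameters.
\item[(T2)] Let $\Theta$ be non-degenerate with graph of genus $\gamma$. If it is trivalent, then $\dim\sigma_\Theta=l+\gamma-1$. If it is trivalent except for one $4$-valent vertex, or for two $4$-valent vertices joined by two edges, then the dimension is $l+\gamma-2$. Otherwise it is smaller \cite[Proposition~3.9]{GM07}.
\end{itemize}

\subsection{Periods and torsion points}
Consider a marked curve over a real valued field whose reduction has the graph of a weightless type $\Theta$. Let $\chi\in N_0^\vee$ pair integrally with all slopes of $\Theta$. The products of cross-ratios that give the periods and the Abel--Jacobi map of a Mumford curve \cite{MD73,Ich20} yield the following.
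\begin{itemize}
\item[(P)] The divisor $\sum(\chi\cdot n_i)o_i$ is the divisor of a function with slopes $\chi\cdot u_e$ if and only if $\Pi(\chi,\gamma):=U_{\chi,\gamma}\prod_eq_e^{\gamma_e(\chi\cdot u_e)}$ equals $1$ for every cycle $\gamma=\sum\gamma_ee$. Here $U_{\chi,\gamma}$ is a unit of the completed local ring of $\oCM_{g,l}$ at the reduction, and it is multiplicative in $\chi$ and $\gamma$.
\end{itemize}
Finally, let $E$ be the generic elliptic curve over $\overline{k(j)}$, and write $N=N'p^a$ with $N'$ prime to $p$. We need Igusa's theorem \cite{Igu68}; see also \cite[Corollary~12.6.2]{KM85}.
\begin{itemize}
\item[(I)] The automorphisms of the pair $(\overline{k(j)},E)$ over $k(j)$ act on $E[N]\simeq(\ZZ/N')^2\times\ZZ/p^a$ through the full group $\mathrm{SL}_2(\ZZ/N')\times(\ZZ/p^a)^\times$.
\end{itemize}
At a {\em cusp}, i.e., a place over $j=\infty$, Tate's uniformization gives a tropicalization $E\to\RR/\ZZ$. It maps $E[N]$ onto $\frac1N\ZZ/\ZZ$ with kernel $\mu_{N'}$.

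\section{The proof of the main result}

Throughout this section, $V$ is a component of $V_{g,\Delta}^\irr$. We first attach to $V$ certain subsets of $\Delta\cap\ZZ^2$, its supports, and describe moves between them. We then use the moves to lower the genus and to reach a support that determines $V$.

\subsection{Supports}
For a weightless type $\Theta$, let $X_\Theta$ be the variety of possible leading terms. Its points consist of a stable curve with the graph of $\Theta$, non-zero gluing parameters $q_e$, and rational maps from the components to $\TT$ with orders $u_e$, whose two leading coefficients at each node differ by $q_e^{u_e}$. Let $Z_\Theta$ be its image in the product of the moduli spaces of the vertices. The fibers of $X_\Theta\to Z_\Theta$ are cosets of a diagonalizable group of dimension $\dim\sigma_\Theta$. We call $\Theta$ {\em good} if $\dim\sigma_\Theta+\dim Z_\Theta\le d$. This holds if $\Theta$ is {\em regular}, i.e., if $\dim\sigma_\Theta+\sum_w(\operatorname{val}(w)-3)=d$.

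The following is a variant of the balancing property used in \cite{CHT25}.

\begin{lemma}\label{lem:good}
Suppose that a good type $\Theta$ arises from a valuation. Then there is a $d$-dimensional component $X$ of $X_\Theta$, containing the leading terms for this valuation, such that every real or lexicographic point of $\sigma_\Theta$ arises from a valuation whose leading terms are generic in $X$.
\end{lemma}
\begin{proof}
Take an affine \'etale chart $U$ of $\oCM_{g,l}$ at the reduction, with boundary $\prod q_e=0$, and sections of the universal curve through the components. The moduli point of $C$, the $q_e$, and the values of $f$ at the sections define a point in the product of $U$ and a torus. Its closure $Y$ has dimension $d$.

Consider the initial degenerations $\ini_wY$, with weight zero on $U$. They are empty or of pure dimension $d$, and their points are the leading terms of the points of $Y$ of weight $w$. They are constant on the cones of a finite fan, and $\ini_{w+\epsilon w'}Y=\ini_{w'}\ini_wY$; see \cite{Gub13,MS15}, and \cite{FR16} for higher rank. A point of weight $w\in\sigma_\Theta$ has type $\Theta$, since lengths and positions determine slopes. Thus $\ini_wY$ is a union of components of $X_\Theta$ over $U$. These are invariant under the torus whose cocharacters span $\sigma_\Theta$. So $\ini_wY$ is locally constant, and hence constant, on $\sigma_\Theta$.
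\end{proof}

By coarsening, all faces of such a $\Theta$ occur. If $\Theta$ is regular, then $X$ dominates the moduli of the vertices. By composition, all resolutions of the vertices into trees then occur as well.

\begin{definition}
A set $B\subseteq A\subseteq\Delta\cap\ZZ^2$ with $g$ {\em inner points}, i.e., points outside $B$, is a {\em support} of $V$ if the type dual to some regular triangulation with vertex set $A$ occurs.
\end{definition}

The height functions for which all points of $A$ are vertices form a convex cone, and its inner walls are flips of strictly convex quadrilaterals. These walls are regular types. Hence {\em all} regular triangulations with vertex set $A$ occur if one does.

\begin{proposition}\label{prop:support}
Every component has a support.
\end{proposition}
\begin{proof}
Some curve of $V$ passes through $d$ generic points of $\TT$. Giving their coordinates independent valuations, we see by (T1) that a trivalent non-degenerate type of genus $g$ occurs. Among such types, choose one that maximizes the total area of the triangles dual to its vertices. Glue these triangles along the sides dual to the edges, and call the resulting flat surface $S$. It suffices to show that the angles of $S$ are $2\pi$ at the interior vertices and at most $\pi$ at the boundary vertices. Indeed, $S$ is then a convex polygon by Gauss--Bonnet, so $S=\Delta$.

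By (T2), a facet of the cone of our type is of one of two kinds. In the first, a triangular cycle is contracted or a double edge is formed; then a vertex of $S$ of angle $2\pi$ {\em sinks} into a triangle or a segment. In the second, one edge is contracted, two triangles form a quadrilateral $Q$, and all three resolutions of the $4$-valent vertex occur. The quadrilateral $Q$ has no reflex angle, since otherwise a triangulation of the convex polygon with the same sides would have larger area.

Suppose that $Q$ has a straight angle, so that two edges leave the vertex in the same direction, and that one of them is bounded. Take the resolution that merges these two edges, and slide the new vertex along them until it meets another vertex. By (T2), we get a regular type with one $4$-valent vertex. This vertex is dual to a trapezoid larger than the triangle of the vertex we met, and triangulating it contradicts maximality. Thus either $Q$ is strictly convex, and the facet is a {\em flip} to another maximal type on $S$, or the two edges are legs, and a boundary vertex of angle $\pi$ sinks into a segment.

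View the position of each vertex of the tropical curve as a constant $1$-form on its triangle. This identifies the curves of our type with the classes in $H^1(S,\text{vertices};\RR)$ whose local piecewise linear primitives are strictly concave across the edges. Suppose that a vertex $z$ of $S$ has too large an angle. Starting from a general class, lower the value of the primitive at $z$ by $t$, let $t\to\infty$, and flip whenever necessary.

The vertex $z$ cannot sink, because of its angle. Nor can another vertex $m$ sink: at $t=0$, the value at $m$ exceeds the value interpolated from the triangle or segment in question, and the difference does not decrease with $t$. Since the slopes are bounded, only finitely many triangulations of $S$ appear, so the last one persists forever. On it, the piecewise linear function equal to $-1$ at $z$ and to $0$ at the other vertices is locally concave. Hence it is constant near $z$ along every straight segment through $z$. If $z$ is on the boundary, this fails along a boundary edge. If $z$ is interior, it forces $z$ to be the only vertex of $S$. Both are contradictions.
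\end{proof}

\begin{lemma}\label{lem:exchange}
If $\overline V$ contains a component $V'$ of genus $g-1$ with support $A'$, then $V$ has a support of the form $A'\cup\{m\}$.
\end{lemma}
\begin{proof}
Take an equation $\sum a_mx^m$ of a curve in $V'$, over a complete valued field, that induces a triangulation with rationally independent heights on $A'$. Let $\nu$ be the concave hull of $m\mapsto\log|a_m|$. The affine cone over $\overline V$ has dimension $|A'|+1$. So it contains a closed irreducible curve through our point on which the $a_m$ with $m\in A'$ are constant. On its connected analytification, $\max_m(\log|a_m|-\nu(m))$ is continuous and unbounded, and it vanishes at our point. Where it takes a small general positive value, the heights have rational rank $l+g$. This gives a valuation of $\KK$ whose tropical curve is simple by (T1), and whose subdivision refines our triangulation and has two more triangles.

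Suppose that an old triangle has $e$ new vertices on its sides, and that the part of the curve dual to it has Betti numbers $b_0,b_1$. Then it contains $1+e+2b_1-2(b_0-1)$ new triangles. Moreover, $e\ge3(b_0-1)$, since each component has legs dual to all three sides. If $b_0>1$, then this triangle and its three neighbors would all gain a triangle, which is too many. So $b_0=1$ throughout. Thus either one triangle contains a cycle, or one edge acquires one vertex. In both cases, the refinement is a triangulation with one more vertex.
\end{proof}

Call a set $A\supseteq B$ {\em rigid} if it admits a regular triangulation and an ordering of the inner points with the following property: each inner point, together with those of its neighbors that are earlier or belong to $B$, generates $\ZZ^2$.

\begin{lemma}\label{lem:rigid}
{\rm(1)} If $A$ is a support of $V$, then $\lat A\subseteq M(V)$, and the index is prime to $p$.

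{\rm(2)} A rigid set is a support of exactly one component.
\end{lemma}
\begin{proof}
(1) If $L_\chi$ is trivial, then $\chi$ pairs integrally with the slopes, which gives the inclusion. If $\chi$ pairs integrally with them and $L_{p\chi}$ is trivial, where $p>0$, then $\Pi(\chi,\gamma)^p=1$ for all $\gamma$. Hence $L_\chi$ is trivial by (P).

(2) The type is trivalent, so the completed local ring is $k[[q_e]]$. Write down (P) for a basis of $\ZZ^2$ and the $g$ cycles dual to the inner points. By rigidity, the matrix of exponents defines a surjection onto $\ZZ^{2g}$. After multiplying the $q_e$ by suitable units, we may therefore assume that all $U_{\chi,\gamma}=1$, and the equations define a connected subtorus. The completed local ring of its closure at the origin is a completed monoid algebra. It embeds into a field of Hahn series by means of a general point of the cone. This gives a curve with the required tropicalization, which is generic in some component. The generic marked curve of any component with support $A$ is a specialization of this one and has as many moduli. So the two components coincide.
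\end{proof}

We say that $V$ {\em drops} to a component $V'$ of genus $g-1$, or to the lattice $M(V')$, if $f$ specializes to the generic map of $V'$ with two points of the source identified. In this case $V'\subset\overline V$.

\begin{lemma}\label{lem:krull}
Suppose that $f$ specializes to a stable map whose image is integral and meets the boundary at $l$ distinct points of the one-dimensional orbits. Suppose also that its connected contracted subcurves have arithmetic genus zero and map to $\TT$. Then for every non-separating node $e$, there is a drop of $V$ that specializes to this map, with its node specializing to $e$.
\end{lemma}
\begin{proof}
The closure of $[f]$ in the scheme of maps over an \'etale chart of $\oCM_{g,l}$ has dimension $d$. Take a component of $\{q_e=0\}$ through the given map; it has dimension $d-1$. Its generic member has one non-contracted component, of genus $g'<g$, whose image depends on at most $l+g'-1$ parameters. A contracted tree attached at $a\ge3$ points lowers the genus by $a-1$ and has at most $a-3$ moduli. Hence there are no such trees, $g'=g-1$, and the image is generic in a component.
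\end{proof}

\subsection{The moves}\label{subsec:moves}
Let $A$ be a support. We say that $m\in A$ can be {\em moved} to $m'$ if replacing $m$ by $m'$ gives a support. In the rest of the proof, polygons have their vertices in $A$ unless stated otherwise. Their {\em boundary points} and {\em interior points} are those belonging to $A$, and the boundary points cut the sides into {\em segments}.

A polygon is {\em narrow} with respect to a side if all its points of $A$ lie on this side and on one parallel line. It is {\em exceptional} if it is a triangle whose boundary points are the vertices and the midpoints of two or three sides. An inner point $m$ is {\em free} in $P$ in either of the following cases:
\begin{itemize}
\item $m$ is the only interior point of $P$;
\item $P$ has no interior points, $m$ lies inside a side, and $P$ is neither exceptional nor narrow with respect to this side.
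\end{itemize}
We then set $F:=(A\cap P)\setminus\{m\}$, and call the image of $m$ in $\ZZ^2/\lat F$ its {\em class}.

\begin{proposition}\label{prop:moves}
Let $m$ be an inner point of $A$.
\begin{itemize}
\item[(M1)] If $a,b\in A$ and $m$ is the only point of $A$ between them, then $m$ can be moved to $a+b-m$.
\item[(M2)] If $m$ is free in $P$, then it can be moved to any $m'\in P\setminus F$ with $\lat{F,m'}=\lat{F,m}$.
\item[(M3)] Let $m$ be free in $P$. If its class is zero, or if $F$ is tame and contains two consecutive points of $B$, then $V$ drops to a lattice containing $A\setminus\{m\}$.
\item[(M4)] Let $P$ be a trapezoid, narrow with respect to a side on which $m$ separates segments of lengths $w_1,w_2$. Let $w'$ be the length of a segment on the opposite side. If $w_1>w'$, then $m$ can be moved so that the lengths become $w_1-w'$ and $w_2+w'$. If $w_1<w'$, then $m$ can be moved to the opposite side. If $w_1=w'$, then $V$ drops to a lattice containing $A$.
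\end{itemize}
\end{proposition}

Consider a map from a curve to $\TT$ whose zeroes and poles $o_i$ have orders $u_i$ dual to the segments of a polygon. For two segments $a,b$ on the same side, the {\em ratio} $\rho_{ab}$ is the quotient of the values at $o_a$ and $o_b$ of the primitive character orthogonal to $u_a$.

\begin{lemma}\label{lem:sep}
If the ratios of two different pairs are constant on an irreducible hypersurface $S\subset\CM_{0,n}$, then the polygon is exceptional. Moreover, each curve in $S$ has an involution that preserves the $u_i$ and has three orbits on the marked points.
\end{lemma}
\begin{proof}
Let the pairs be $\{a,b\}$ and $\{c,c'\}$. Choose a coordinate with $t_a=0$ and $t_b=\infty$. Then $S$ is a translate of a subtorus on which $\prod_{i\in I}t_i^{k_i}$ is constant, where $k_i$ is proportional to $\det(u_a,u_i)$ and $I$ is the set of $i$ with $k_i\ne0$. Up to a monomial, $\rho_{cc'}$ is the product of the factors $((t_c-t_j)/(t_{c'}-t_j))^{h_j}$, with $h_j$ proportional to $\det(u_c,u_j)$. The coordinates outside $I\cup\{a,b\}$ vary freely on $S$. So $c,c'\in I$, there are no such coordinates, and some $j\in I$ has $h_j\ne0$.

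The zeroes of $t_c-t_j$ and of $t_{c'}-t_j$ on $S$ must cancel against those of other binomials. Two binomials share a component only if they involve all variables of $I$, so $|I|\le4$. If $I=\{c,c',j\}$, then these two binomials have the same divisor, which gives $k_c=k_{c'}$ and $t_ct_{c'}=t_j^2$. If $I=\{c,c',j,j'\}$, then they cancel against $t_{c'}-t_{j'}$ and $t_c-t_{j'}$. This gives $k_c=k_{c'}=-k_j=-k_{j'}$, $h_j=h_{j'}$, and $t_ct_{c'}=t_jt_{j'}$, so $u_j=u_{j'}$. In both cases $u_c=u_{c'}$, and $u_a=u_b$ by symmetry. The involution is $t\mapsto t_ct_{c'}/t$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:moves}]
For (M1), let $P$ be a minimal triangle with side $[a,b]$. In all cases set $F:=(A\cap P)\setminus\{m\}$ and $n:=|F|$. Add the points of $A\setminus P$ to $P$ in the order of their distance from $P$, breaking ties by a general linear function, and give each a much smaller height than the preceding ones. We obtain a regular subdivision into $P$ and triangles, whose cone has dimension $d-n+2$.

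In the dual curve, replace the edge dual to each side of $P$ by parallel edges, one for each segment. On a neighboring component, the character orthogonal to these edges is a power of a coordinate. So the moduli of the neighbor are roots of the ratios at $P$, and it does not degenerate as long as these ratios differ from $0,1,\infty$. We use four types, which differ near the vertex dual to $P$.
\begin{itemize}
\item $\Theta^1$: the vertex has genus one and $n$ edges.
\item $\Theta^0$: the vertex is rational, with $n$ edges and a contracted loop.
\item $\Theta(m')$, for $m'\in\partial P\setminus F$: the vertex is rational with $n+1$ edges, two of which, $a$ and $b$, are dual to the segments at $m'$.
\item $\Theta^\flat(m')$: the same, but $a$ and $b$ merge at a trivalent vertex before they reach the neighbor.
\end{itemize}
The type $\Theta(m')$ is good. If it occurs, then by Lemma~\ref{lem:good} we may take the vertex generic in $\CM_{0,n+1}$. We can then degenerate it to any regular triangulation of $P$, with either order of $a$ and $b$. So $m$ can be moved to $m'$, and (M1) follows. The type $\Theta^\flat(m')$ is also good: its cone has one more dimension, and its moduli satisfy the non-trivial equation $\rho_{ab}=1$. Both $\Theta(m')$ and $\Theta^1$ are faces of it.

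\step{The elliptic vertex.} Let $m$ be free. We claim that $\Theta^1$ occurs with an elliptic component $(E;o_1,\dots,o_n)$ that has $n-2$ independent moduli and non-constant ratios. If $m\in P^\circ$, triangulate $P$ by joining $m$ to $F$, and give the dual cycle general infinitesimal lengths. They have rational rank $n-2$, and coarsening proves the claim.

If $m\in\partial P$, start from $\Theta(m)$. Here $\rho_{ab}=\mu^h$, where $\mu=1$ means that $a$ and $b$ collide on the neighbor. Since $P$ is not narrow, $\rho_{ab}$ is a monomial in at least three of the $t_i$. So the divisor $\mu=1$ lies over a hypersurface of $\CM_{0,n+1}$, and the other ratios are non-constant there by Lemma~\ref{lem:sep}. Composing with the valuation of this divisor, we get $\Theta^\flat(m)$ with $n-3$ moduli. Making its cycle infinitesimal proves the claim.

As in \cite{BT25}, consider the group of divisors of degree zero supported on the $o_i$, modulo the divisors of characters. It is $G^*\oplus\ZZ^{n-3}$, where $G^*$ is dual to $G:=\ZZ^2/\lat F$. The marked points amount to a homomorphism $\xi\colon G^*\to E$ and a point $\theta\in E^{n-3}$. By the count of moduli, $j(E)$ and $\theta$ are algebraically independent.

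A cusp turns $\xi$ into a homomorphism $G^*\to\RR/\ZZ$, i.e., into an element of $G$. Suppose that the slopes of the limit cycle are dual to the vectors from a point $m'$ to $F$. Summation by parts along the cycle shows that this element is the class of $m'$, up to sign. In particular, some cusp gives the class of $m$. Conversely, if a cusp gives the class of $m'$, then we obtain any such cycle by choosing a suitable Gauss valuation on $\theta$. Marked points with the same position on the cycle keep distinct reductions, because their difference is either generic or a non-zero torsion point.

\step{Proof of {\rm(M2)}.} The class of $m'$ is a unit multiple of that of $m$, so by (I) it comes from a cusp. If $m'\in P^\circ$, we obtain the triangulation in which $m'$ is joined to $F$. If $m'\in\partial P$, put all marked points but one on the same component. Since $\lat{F,m'}=\lat{F,m}$, the polygon with boundary points $F\cup\{m'\}$ is not exceptional. By Lemma~\ref{lem:sep}, the neighbors do not degenerate. So $\Theta^\flat(m')$ occurs, and hence so does $\Theta(m')$.

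\step{Proof of {\rm(M3)}.} Some cusp gives the class zero. In the second case this follows from (I), since $G$ is cyclic of order prime to $p$. So $E$ degenerates to an irreducible nodal curve with $n-3$ moduli.

A separable cover of $\PP^1$ by $\PP^1$ of degree at least two has at most two points of total ramification. So a rational curve with no ratio equal to $1$ maps generically injectively to $\TT$. This shows that $\dim Z_{\Theta^0}\le n-3$, so $\Theta^0$ is good.

To see that $\Theta^0$ occurs, suppose that some ratio becomes $1$ on the nodal curve. Then the normalizations fill a hypersurface of $\CM_{0,n}$, and on each of them the pair of branches of the node moves. So the map is a multiple cover. It factors through an involution with three orbits of marked points. This follows from Riemann--Hurwitz if only one ratio is $1$. Otherwise it follows from Lemma~\ref{lem:sep}: the involution changes the map by an element of $\TT[2](k)$, and this element is trivial because either $p=2$ or there is an unmarked fixed point. The quotient has three marked points, so it maps generically injectively, and the involution exchanges the branches of the node. Thus the three orbits, viewed as divisors of degree two, are linearly equivalent on the nodal curve. Their differences lie in $G^*$, so they are equivalent on $E$ as well. Then $E$ has such an involution too, and one of its ratios is $\pm1$, a contradiction.

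Now make the loop infinitely longer than all other data, and coarsen. We get a stable map with a single node, whose normalization has a tropicalization with slopes dual to $\lat{A\setminus\{m\}}$. Lemma~\ref{lem:krull} gives the drop.

\step{Proof of {\rm(M4)}.} This is a version of the elevator moves of \cite{CHT23}. Start from $\Theta(m)$, and let $a,b,c$ be the edges of weights $w_1,w_2,w'$. Call the neighbor adjacent to $a$ and $b$ the lower vertex. The moduli are roots of the $n-2$ independent ratios between the values of a single character at the $n-1$ parallel edges. Each collision below removes one modulus and adds one length, so all the types are good.

Let $a$ and $c$ collide on the component of $P$. If $w_1=w'$, the new edge is contracted and non-separating, and we conclude as in (M3). Otherwise, slide the new trivalent vertex to the far end of the heavier of $a$ and $c$. The lighter one now leaves the lower vertex and bypasses the vertex of $P$. Let it collide with $b$ on the lower component, and slide the new vertex along $b$ to the vertex of $P$. The result is $\Theta(m')$ for the required point $m'$.
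\end{proof}

\subsection{Lowering the genus}
In this subsection and the next, $V$ is primitive, $g\ge2$, and $(*)$ holds. All supports are tame by Lemma~\ref{lem:rigid}. Let $r(R)$ be the number of interior points of a polygon $R$. We call $R$ {\em diagonal} if it has exactly four boundary points $c_0,z_+,c_{r+1},z_-$, and it has $r\ge2$ interior points $c_1,\dots,c_r$, lying in this order on $[c_0,c_{r+1}]$. We call it {\em thin} if, moreover, the {\em apexes} $z_\pm$ are equidistant from this diagonal.

\begin{lemma}\label{lem:diag}
{\rm(1)} If $R$ is diagonal but not thin, then some $c_j$ can be moved off the diagonal within $R$, without changing $\lat A$.

{\rm(2)} If $\Delta$ is thin, then $V$ drops to a lattice containing $A$.
\end{lemma}
\begin{proof}
Let $x$ be the point where $[z_+,z_-]$ meets the diagonal. If $x\in[c_{j-1},c_{j+1}]$, then $c_j$ is free in $\conv(c_{j\pm1},z_\pm)$. For (1), add to $c_j$ the class of the nearer apex, and take the representative in the triangle spanned by $c_{j\pm1}$ and the farther apex.

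In (2), we have $x\notin\lat A$ by $(*)$. The points of $\lat F$ on the diagonal are symmetric about $x$. So if the class of $c_j$ is non-zero, then $c_j$ can be moved to either side of $x$, strictly closer to $x$ than both $c_{j\pm1}$. First arrange that there are inner points on both sides of $x$. Then repeatedly move the farther of the two points adjacent to $x$, keeping it on its side. This cannot go on forever, so we meet a point of class zero, and (M3) applies.
\end{proof}

\begin{proposition}\label{prop:weak}
The component $V$ drops to a tame lattice.
\end{proposition}
\begin{proof}
Assume the contrary. Then $\Delta$ is never thin. By (M3), every free point has non-zero class, so by (M2) it can be moved into any triangle spanned by points of $F$. By repeating (M4), a point inside a parallel side of a narrow trapezoid can be moved to the opposite side.

To {\em rearrange} $R$ is to move interior points of $R$, one at a time, to points of $R$. We call $R$ {\em wide} if $r(R)\ge1$ and no rearrangement makes it thin. The {\em size} of $R$ is the pair $(r(R),\operatorname{Area}R)$, ordered lexicographically.

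\step{Step 1. Let $K\subset R$, with $K$ thin and $R$ not thin, and let three boundary points of $K$ lie on $\partial R$. After rearranging $R$, there is $K'\subset R$ with $r(K')=r(K)-1$ and with at least four boundary points, including these three. If the apexes lie on $\partial R$, then $K'=K$.}

Since $R$ is not thin, some $z\in A\cap R$ lies outside $K$ and off the line of the diagonal, say on the side of $z_+$. Choose it so that $U:=\conv(c_0,c_{r+1},z_+,z)$ is minimal.

Suppose first that $z_+\in\partial U$. If $U$ is a narrow trapezoid, move $c_1$ to $[z_+,z]$. Otherwise $c_1$ is free in $U$, and we move it into the triangle spanned by $z$ and a side of $K$ through $z_+$ that faces $z$. In both cases $c_1$ leaves $K^\circ$.

Now suppose that $z_+\in U^\circ$. Then the three given points are $c_0,z_-,c_{r+1}$. Move $z_+$ to a point $z'\in\conv(c_0,c_1,z)$, and set $K':=\conv(c_0,z',c_{r+1},z_-)$. If $c_2$ is free in $\conv(c_1,c_{r+1},z,z')$, move it into $\conv(c_{r+1},z,z')$, which misses the interior of $K'$. If it is not free, then $r=2$, and $z'$ and $c_2$ are the midpoints of $[c_1,z]$ and $[c_1,c_3]$. In that case we move $z_+$ to the midpoint of $[c_3,z]$ instead, which has the same class, and apply the previous paragraph.

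\step{Step 2. Let $R$ be wide with $r(R)\ge2$. Let $z$ be a vertex of $R$, and $\tau$ a triangle spanned by other boundary points. After rearranging $R$, there is $R'\subseteq R$ with the vertices of $\tau$ on its boundary, such that either an interior point of $R$ is free in $R'$, or $R'$ is wide and of smaller size. Moreover, $R'$ has at least four boundary points if $R^z:=\conv((A\cap R)\setminus\{z\})$ does.}

In the second alternative, it suffices to find $R'$ of smaller size with $r(R')\ge1$: if it is not wide, we make it thin, apply Step~1, and repeat. So we are done if $R^z$ has an interior point, or if we can move an interior point to $\partial R$.

Otherwise, the interior points $c_1,\dots,c_r$ of $R$ lie on the arc of $\partial R^z$ that faces $z$. Let $c_0,c_{r+1}$ be the ends of this arc. Among the rearrangements with this property, choose one that minimizes the area of $R^z$. Take a boundary point $y\ne z,c_0,c_{r+1}$ of $R$, and $1\le j\le r$ such that $[z,y]$ meets $[c_{j-1},c_{j+1}]$. Then $c_j$ is free in $\conv(z,c_{j\pm1},y)$, and it can be moved into $\conv(c_{j\pm1},y)$. If it lands on $\partial R$ or in the interior of the new $R^z$, we are done; the other $c_i$ remain boundary points of $R^z$. So it lands on $[c_{j-1},c_{j+1}]$. By minimality, $c_j$ was already inside a side of $R^z$.

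If $R^z$ is a triangle, then its vertices are $c_0$, $c_{r+1}$, and a third point of $\partial R$. All the $c_i$ then lie on one side. So $R^z$ is not exceptional, and either $c_j$ is free in it or it is narrow. If it is a narrow trapezoid, move $c_j$ to the opposite side, which lies on $\partial R$. If it is a narrow triangle, then $R$ is diagonal and not thin. By Lemma~\ref{lem:diag}, we can move a point off the diagonal. Then this point lies on $\partial R$, or the new $R^z$ has an interior point and at least four boundary points.

\step{Step 3. If $R$ is wide and $\tau$ is a triangle spanned by its boundary points, then after a rearrangement $\tau$ contains a point of $A$ other than its vertices.}

This is clear if $r(R)=1$ or $R=\tau$. Otherwise it follows from Step~2 by induction on the size.

\step{Step 4. No wide polygon has a tame set of at least four boundary points that includes two consecutive points $b,b^+$ of $B$.}

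Let $R$ be a counterexample of minimal size. By (M3), $r(R)\ge2$. Choose a boundary point $y$ such that $\{b,b^+,y\}$ is tame, and set $\tau:=\conv(b,b^+,y)$. Suppose that $R=\tau$. Then one of the other two sides, say $[b,y]$, consists of several segments. Its length is prime to $p$, so by (M1) we may assume the same of its first segment, and we replace $y$ by the end of this segment. Thus we may assume that $R$ has a vertex $z\notin\tau$.

If $R^z$ has only three boundary points, use Step~3 to bring a point into the triangle spanned by $z$ and its two neighbors. By minimality, $r(R)$ does not change, and now $R^z$ has at least four boundary points. Step~2 gives either a smaller counterexample or a free point to which (M3) applies. Both are impossible.

\step{Step 5. Conclusion.} Step~4, applied to $\Delta$, shows that $B$ lies on a line $\Lambda$ modulo $p>0$. Every support has an inner point $m\notin\Lambda$. We claim that $m$ hides all the other inner points.

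Otherwise some $R_b(m)$ has an interior point. Its boundary points are tame, so by Step~4 we can make it thin. If its apexes are $b^\pm$, we apply Step~1 with $R=\Delta$ and repeat the argument with fewer interior points. So we may assume that the apexes are $b$ and $m$. Suppose that all the $c_i$ lie in $\Lambda$, and take $c_j$ as in the proof of Lemma~\ref{lem:diag}. The point $b+m-c_{j-1}\in\lat F$ lies on the line of the diagonal but not in $\Lambda$, so $c_j$ can be moved out of $\Lambda$ along the diagonal. Thus we may assume that some $c_i\notin\Lambda$. Then $\conv(B\setminus\{b\})$ has the interior point $m$ and a tame set of at least five boundary points. This contradicts Step~4 and proves the claim.

By Lemma~\ref{lem:hidden}, in every support all inner points lie in the same non-empty set of corners. Since $g\ge2$, no move changes this set. Let $T_b$ belong to it. By Step~3, the set $B\setminus\{b\}$ spans no triangle. So $\Delta$ is a triangle with apex $b$, the corner $T_b$ is the only one in the set, and the inner points lie on a ray from $b$. No move changes this ray either. By $(*)$, the base has length at least three, so some triangle spanned by $b$ and a segment of the base meets the ray only at $b$. This contradicts Step~3.
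\end{proof}

\subsection{Preserving the lattice}

\begin{lemma}\label{lem:reorder}
Suppose that $V$ drops to $V'$, that $V'$ drops to $V''$, and that $M(V')=M(V'')$ is tame. Then $V$ drops to a primitive component.
\end{lemma}
\begin{proof}
We may assume that $V'$ is not primitive. Let $C'$ be its generic curve, and $o,o'$ the two identified points. Let $\chi\notin\ZZ^2$ be such that $L_\chi$ is trivial on $C'$, and let $\phi$ be a trivializing function; it is a root of a monomial. On $C$, the bundle $L_\chi$ is non-trivial of order prime to $p$. So it remains non-trivial on the nodal curve, and $\phi(o)/\phi(o')$ is a root of unity different from $1$.

Now degenerate $(C';o_i,o,o')$ according to the second drop. The points $o$ and $o'$ do not tend to the boundary, near which the maps are embeddings. Since $\phi(o)/\phi(o')\ne1$, they do not tend to the same connected contracted subcurve. After gluing them, we may apply Lemma~\ref{lem:krull} to a node $e$ that is non-separating in the limit of $C'$. Let $V^*$ be the resulting component.

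Suppose that $L_\chi$ is trivial on $V^*$ for some $\chi\notin\ZZ^2$. Then it is trivial on $V''$, and hence on $V'$. The two trivializations become proportional on the limit of $C'$ normalized at $e$, since this curve is connected. But one of them takes equal values at $o$ and $o'$, and the other does not. Thus $V^*$ is primitive.
\end{proof}

\begin{proposition}\label{prop:drop}
The component $V$ drops to a primitive component.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:weak}, $V$ drops to some $V'$ with a tame lattice $M'$. Choose $M'$ maximal, and suppose that $M'\ne\ZZ^2$. If $g\ge3$, then $V'$ drops to $M'$ by induction and Lemma~\ref{lem:prim}. If $g=2$ and $M'=M_0$, the same holds by (M3) with $P=\Delta$. In both cases Lemma~\ref{lem:reorder} applies. So let $g=2$ and $M'\ne M_0$.

Fix a vertex $v$ of $\Delta$ such that $B\setminus\{v\}$ is not collinear. If $B$ is tame, we also require $\{v,v^\pm\}$ to be tame. This is possible: if every three consecutive points were collinear modulo $p$, then so would be $B$; and if $B\setminus\{v\}$ is collinear, then the other two vertices serve.

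\step{Step 1. There is a support $A$ with $\lat A\supsetneq M'$ and an inner point in $\overline T_v$.}

Represent a generator of $M'/M_0$ by a point of $\overline T_v$. Together with $B$, it is rigid in $M'$. There is only one component of genus one with lattice $M'$ (see \S\ref{subsec:main}, where the case $g=1$ is proved independently). So this set is a support of $V'$, and Lemma~\ref{lem:exchange} extends it to a support $A$ of $V$.

Suppose that $\lat A=M'$. Take $\chi\notin\ZZ^2$ such that $L_\chi$ is trivial on $V'$. The reduction of $L_\chi$ is non-trivial, and it is given by a root of unity for each cycle. These roots are constant on the components of the varieties $X_\Theta$. By Lemma~\ref{lem:good}, there is an inner point $m$ that is {\em twisted}: every regular triangulation of $A$ arises from a valuation for which the cycle dual to $m$ has a non-trivial root. Let $m'$ be the other inner point.

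Suppose that $m$ is the only interior point of a polygon $P$ that has two consecutive points of $B$ on its boundary. In the notation of \S\ref{subsec:moves}, the group $G$ is cyclic and $\xi(\chi)\ne0$. By (I), some cusp is injective on $\xi(G^*)$. As in (M2), we can then move $m$ into any triangle spanned by points of $F$, in such a way that $\lat{F,m}$ grows and is no longer contained in $M'$. If $m'\notin\overline T_v$, we use $P=R_v(m')$ and the triangle $\overline T_v$. If $m'\in\overline T_v$, any $P$ will do. By Lemma~\ref{lem:hidden}, one exists unless $m\in[m',b]$ and $m'\in T_b$ for some $b$.

In this remaining case $m\in\overline T_v$, and $m'$ is the only interior point of $P':=\conv(m,B\setminus\{b\})$. If $\xi(\chi)\ne0$ for $P'$, we argue as above with $m'$. So let $\xi(\chi)=0$. If $m'$ had class zero, then $L_\chi$ would stay non-trivial on the component produced by (M3), contrary to the maximality of $M'$. So we can move $m'$ into a triangle that misses the part of the ray from $b$ that lies in $T_b$ beyond $m$. A triangle spanned by $B\setminus\{b\}$ serves. If that set is collinear, then one of the at least three triangles spanned by $m$ and a segment of the base serves. The point $m$ stays twisted. Being a vertex of $P'$, it does not lie on $[m',b^\pm]$. So the previous paragraph now applies.

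\step{Step 2. For such a support, $V$ drops to a lattice containing $A$.}

This contradicts the maximality of $M'$ and completes the proof. All moves below preserve $\lat A$, and by (M3) we may assume that free points have non-zero class. It suffices to reach a support with inner points $m_1,m_2$ such that $\lat{B,m_2}=\lat A$ and $m_1\in R_v(m_2)^\circ$. Indeed, the boundary points of $R_v(m_2)$ are then tame, by the choice of $v$ if $B$ is tame, and because $m_2$ is off the line of $B$ modulo $p$ otherwise. So (M3) applies.

By Lemma~\ref{lem:hidden}, we may label the points so that $m_1\in\overline T_v$ does not hide $m_2$, and so that $m_1\in T_v$ if either point lies in $T_v$. Set $P':=\conv(m_1,B\setminus\{v\})$. If $m_2\notin P'$, then, say, $m_2\in R_{v^+}(m_1)^\circ$, and we move it into $\conv(m_1,v^+,v^{++})\subset P'$. The point $m_2$ does not lie inside a parallel side of a narrow trapezoid $P'$. Indeed, the opposite side would lie on $\partial\Delta$, which forces $m_1,m_2\in M_0$. Hence $m_2$ is free in $P'$, unless $\Delta$ is diagonal with diagonal $[v^-,v^+]$.

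Suppose that $m_2$ is free in $P'$. Choose $a$ such that $m_2+am_1$ generates the cyclic group $\lat A/M_0$. Move $m_2$ to a representative of this element in $\conv(v^\pm,y)$, where $y\in B\setminus\{v\}$ is farthest from $[v^-,v^+]$. We are done unless both points now lie on $[v^-,v^+]$. If some point of $B\setminus\{v\}$ has height strictly between $0$ and that of $y$, we avoid this by adding its class. If there is no such point, then $\Delta$ is diagonal, since $P'$ is not a narrow trapezoid.

Finally, let $\Delta$ be diagonal. By Lemma~\ref{lem:diag}, either we are done or we can move one point off $[v^-,v^+]$. We then repeat the argument. This time either $m_1\in T_v$, or $m_1$ is on the diagonal and the height of $m_2+am_1$ is not divisible by that of $y$. In both cases the two points do not end up on the diagonal together.
\end{proof}

\subsection{Standard supports}
Rigid subsets of any lattice polygon $D$ are defined as for $\Delta$.

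\begin{proposition}\label{prop:standard}
Let $D\subseteq\Delta$ be a lattice polygon with at least four boundary lattice points that is not a kite, and let $1\le n<|D^\circ\cap\ZZ^2|$. There are rigid sets $A',A^*\subset D$, with $n$ and $n+1$ inner points, such that the following holds. If $A$ is a support of a component and $A\cap D=A'\cup\{m\}$ with $m\notin A'$, then $(A\setminus D)\cup A^*$ is a support of the same component.
\end{proposition}

We need one more move.

\begin{lemma}\label{lem:shift}
Let four consecutive points of $A$ on a line have coordinates $0$, $1$, $1+w_1$, $1+w$. Let $z_\pm\in A$ have heights $\pm1$, and let $[z_+,z_-]$ cross the line at $x\in[1,w]$. Then $w_1$ can be replaced by any integer in $[1,w-1]$ congruent to it modulo $\gcd(2,w,2x)$.
\end{lemma}
\begin{proof}
By (M2), we can change $w_1\in\ZZ/w$ by multiples of $2x-2$. After moving the unit segment to the other end by (M1), we can change it by multiples of $2x$. In both cases the value $0$ must be avoided. Two such steps reach the target. If the intermediate value is $0$ for both orders of the steps, then $w_1$ and the target are both multiples of $2x$, and one step suffices.
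\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:standard}]
Suppose first that $D$ has width two. Let it lie between the rows $\pm1$, with interior lattice points $1,\dots,N$ on row $0$. The inner points of $A'$ will be $1,\dots,i$ and $j,\dots,N$, where $j-i=N+1-n$, and we set $A^*:=A'\cup\{i+1\}$. A triangulation containing the segments of row $0$ shows that both sets are rigid.

Suppose that one outer row contains two adjacent points. The segments joining them to a point of the other outer row cross row $0$ within an interval between consecutive integers. Choose $[i,j]$ to contain this interval. Let $P$ be the convex hull of these three points and of $i$ and $j$; if $i$ or $j$ is not in $D$, replace it by the ends of the corresponding side of $D$. Then $m$ is free in $P$ and $\lat F=\ZZ^2$, so $m$ can be moved to $i+1$.

Otherwise, $D$ is the convex hull of $0$, $N+1$, and two points $z_\pm$, and the midpoint $x$ of $[z_+,z_-]$ is not a lattice point. Choose $i<x<j$. If $x=i+\frac12$ or $x=j-\frac12$, then $i,j,z_\pm$ generate $\ZZ^2$. If not, Lemma~\ref{lem:shift} applies. In both cases $m$ can be moved to $i+1$.

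From now on, $D$ has width at least three. We choose a vertex $v$ by the first applicable rule.
\begin{itemize}
\item[(a)] If $D$ has a side of length at least two, then $v$ is one of its ends.
\item[(b)] If $D$ is a quadrilateral with a primitive corner, then its vertices may be taken to be $0,e_1,w,e_2$, where $w=(w_1,w_2)$ and $w_1>w_2\ge2$. We set $v:=e_2$.
\item[(c)] Otherwise, $v$ is a vertex whose corner has minimal area.
\end{itemize}
Set $D':=\conv((D\cap\ZZ^2)\setminus\{v\})$. Let $s_0,\dots,s_{r+1}$ be the lattice points on the arc of $\partial D'$ facing $v$. The triangles $\conv(v,s_a,s_{a+1})$ are primitive.

Suppose that $n>r$. Then $D'$ has at least two interior lattice points. It has at least four boundary lattice points: otherwise $D$ would have four and $r=0$, which the choice of $v$ excludes. It is not a kite either. If it were, then $v$ would have height at least two over its axis, and the triangle spanned by $v$ and the axis would contain two lattice points of height one. So we apply induction to $D'$ and $n-r$, and add $v$ to both sets. They are rigid in $D$, since each $s_a$ is joined to $v$ and to $s_{a-1}$.

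Now let $n\le r$. The inner points of $A'$ will be $s_1,\dots,s_i$ and $s_j,\dots,s_r$, where $j-i=r+1-n$; any such set is rigid. Set $P:=\conv(A'\setminus\{v\})$, and call its segment $[s_i,s_j]$ the {\em chord}. The point $m$ lies in $P^\circ$ or in $\conv(v,s_i,s_j)$. If $P$ is a triangle, then all inner points of $A'$ lie on the side containing the chord. Hence a point on the chord is free in $P$ unless $P$ is narrow. Note also that $A'\cup\{m^*\}$ is rigid whenever $m^*\in P^\circ$ and $A'\setminus\{v\}$ generate $\ZZ^2$ together.

In each case we choose $y\in\partial D$ such that $[v,y]$ meets the chord, and we set
\[\tau:=\conv(s_i,s_j,y),\qquad Q:=\conv(v,s_i,s_j,y).\]

\step{Case {\rm(a)}.} Let $s_0$ lie on the long side, and take $i=0$ and $y=2s_0-v$. Then $A'\setminus\{v\}$ generates $\ZZ^2$. If $m\notin P$, then its class in $Q$ is non-zero, so we move it into $\tau$. Since $y$ and $v$ are equidistant from the chord and $D$ has width at least three, $P$ is not narrow. So $m$ is free in $P$, and it can be moved to any lattice point of $P\setminus A'$. Moreover, $P^\circ$ contains a lattice point $m^*$. Otherwise $m$ would lie on the chord, and $P$ would be either narrow or twice a primitive triangle with two lattice points inside one side. Set $A^*:=A'\cup\{m^*\}$.

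\step{Case {\rm(b)}.} Here $s_0=0$ and $s_1=(1,1)$. Take $i=0$ and $y=e_1$. If $j=1$, then $m\in P^\circ$ and $A'\setminus\{v\}$ generates $\ZZ^2$, so we are done. Let $j\ge2$. The vertices of $Q$ generate $\ZZ^2$, so a point of $Q^\circ$ can be moved anywhere in $Q$. In particular, it can be moved to the lattice point of $\tau$ with second coordinate $1$. This point is free in $P$, unless it lies on the chord and $P$ is narrow. In that case $P$ has width one, so $m\in Q^\circ$ in any event, and we take $A^*:=A'\cup\{s_1\}$.

Otherwise we may assume that $m$ is free in $P$. Its second coordinate is not divisible by $w_2$, so we can move it into $\conv(0,e_1,w)$. Now $s_j$ can be moved to $s_1$ within $\conv(v,0,s_{j+1})$, by (M2) or (M1). The new polygon $P$ has $m$ in its interior, and its boundary points generate $\ZZ^2$. Moving $m$ to a fixed interior lattice point, we obtain $A^*$.

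\step{Case {\rm(c)}.} All sides of $D$ are primitive. Take real affine coordinates with $v=(0,0)$, $s_0=(1,0)$, and $s_{r+1}=(0,1)$. The height over a side is unimodal along $\partial D$, and the corner at $v$ is minimal. So every other vertex $(a,b)$ has $a,b\ge1$. If the points $s_0,\dots,s_{r+1}$ are collinear, let $y$ be such a vertex farthest from their line. Otherwise let $y$ be any such vertex. Choose $i$ so that $[v,y]$ meets the chord.

Let $\eta$ be the height over the chord, and set $h:=\eta(y)$ and $h':=-\eta(v)$, both positive. In the collinear case, $h'=1<h$. In the other case, $h\ge h'+\eta(s_0)+\eta(s_{r+1})>h'$. So in both cases $h'<h$, and either $P$ has a boundary point with $0<\eta<h$ or it is narrow.

Set $G:=\ZZ^2/\lat\tau$, and let $G_P$ be the subgroup generated by $A'\setminus\{v\}$. Then $G_P$ and $v$ generate $G$. The only points of $A'$ in $\tau$ are its vertices. Since $h\nmid h'$, the representative $m^*$ of $v$ is off the chord, so it lies in $P^\circ$. Set $A^*:=A'\cup\{m^*\}$. It suffices to make $m$ free in $P$ with class $\pm v$.

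If $m\notin P^\circ$, then $m\in Q^\circ$. Adding $v$ to it if necessary, we move it to a point of $\tau$ off the chord. So let $m\in P^\circ$. We may assume that $G_P\ne G$. Now it suffices to make $m$ free in $Q$. Indeed, we can then move it to the representative of an element of $v+G_P$. This point is free in $P$, because it is off the chord if $P$ is narrow.

Since $h'<h$, a non-vertex point of $\tau$ is free in $Q$ unless it lies on a side with respect to which $Q$ is narrow, and at most one of $[s_i,y]$ and $[s_j,y]$ is such a side. The coset $m+G_P$ has a non-zero element: if $G_P=0$, then $P$ is narrow and $0<\eta(m)<h$. So we are done unless $Q$ is narrow with respect to, say, $[s_i,y]$. Let $H\subseteq G$ be the subgroup represented on this side; it contains $v$. If $H\ne G$, then $G_P\not\subseteq H$, so $m+G_P$ has an element outside $H$, and we are done again.

Finally, let $H=G$. Then $Q$ has width one, so $j=i+1$, and we move $m$ to $[s_i,y]$. If $Q$ is a trapezoid, then (M4), with $w'=1$, moves $m$ to $s_i+s_j-v$, which has class $-v$.

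Otherwise $s_i\in[v,y]$. Take $v$ as the origin, and write $s_i=u$ and $y=tu$, where $t\ge3$. The points $s_{i\pm1}$ have heights $\pm1$ over this line, and the segment joining them crosses it at $xu$ with $1\le x\le t/2$. By Lemma~\ref{lem:shift}, either we can move $m$ to $2u$, which has class $-v$, or $t\ge5$ is odd and we can move $m$ to $3u$. In the latter case, move $u$ to $2u$ by (M1). On one side of the line, $A'$ has a point of height at least two. Let $s\in\{s_{i\pm1}\}$ lie on this side, and let $P_1$ be the convex hull of $2u$, $y$, and the points of $A'$ on this side. Then $3u$ is free in $P_1$. The slice of $P_1$ at height one starts at $s$ and has length at least $(t-2)/2>1$. So we can move $3u$ to $s+u\in P^\circ$, which has class $-v$ in $P$. Since $t$ is odd, we can now move $2u$ back to $u$ within $\conv(v,s_{i\pm1},y)$.
\end{proof}

\subsection{The proof of the Main Theorem}\label{subsec:main}
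Condition (1) says that $M_0\subseteq M$, and $(*)$ passes to such lattices. The arithmetic genus of $|\CO(\Delta)|$ is $|\Delta^\circ\cap\ZZ^2|$. By Lemma~\ref{lem:prim}, it therefore suffices to show that there is exactly one primitive component for each $1\le g\le|\Delta^\circ\cap\ZZ^2|$.

Let $g=1$. There is an interior lattice point $m$ with $\lat{B,m}=\ZZ^2$. If $M_0=\ZZ^2$, any point serves; otherwise, represent a generator of $\ZZ^2/M_0$ in a triangle spanned by points of $B$. The set $B\cup\{m\}$ is rigid, so a primitive component exists by Lemma~\ref{lem:rigid}. The generic curve of any component has $l-2$ moduli. As in \S\ref{subsec:moves}, it is given by the generic elliptic curve $E$, a generic point $\theta\in E^{l-3}$, and a homomorphism $\xi$ from the cyclic group $N_0^\vee/\ZZ^2$ to $E$. The component is primitive if and only if $\xi$ is injective. By (I), all injective homomorphisms are conjugate, so the primitive component is unique.

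Let $g\ge2$, and take the sets $A'$ and $A^*$ of Proposition~\ref{prop:standard} for $D=\Delta$ and $n=g-1$. By Lemma~\ref{lem:rigid}, each is a support of a unique component, and both components are primitive. By induction, the first is the only primitive component of genus $g-1$. Now let $V$ be any primitive component of genus $g$. By Proposition~\ref{prop:drop}, it drops to this component. By Lemma~\ref{lem:exchange}, it has a support $A'\cup\{m\}$. By Proposition~\ref{prop:standard}, it has the support $A^*$, which determines it. \qed

\end{document}
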